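# Cohomology jump loci are linear in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the cohomology jump loci of any constructible complex on a semi-abelian variety are finite unions of cosets defined by semi-abelian subvarieties. The base field is any algebraically closed field, and the coefficients are $\ell$-adic or of characteristic $\ell$. This proves a conjecture of Esnault and Kerz. We also extend the Green–Lazarsfeld–Simpson structure theorem to coefficient fields of positive characteristic, in all degrees, for compact Kähler manifolds and smooth quasi-projective varieties.

## 1. Introduction

Let $F$ be an algebraically closed field and $\ell$ a prime invertible in $F$. Let $k$ be an algebraic closure of $\mathbb Q_\ell$ or of $\mathbb F_\ell((t))$. The second choice covers sheaves with coefficients in finite fields.

For a semi-abelian variety $G$ over $F$, put $\Pi(G)=\varprojlim_n G(F)[n]$. This is the quotient of $\pi_1(G)$ classifying separable isogenies; it equals $\pi_1(G)$ for an abelian variety. Let $\widehat G$ be the group of continuous characters of $\Pi(G)$ with values in local subfields of $k$. A character $\chi$ defines a rank one local system $L_\chi$, and we write $K_\chi=K\otimes L_\chi$.

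A *subgroup* of $G$ will always mean a semi-abelian subvariety. A *coset* in $\widehat G$ is a set
$$\{\chi:\ \chi|_{\Pi(G')}=\rho|_{\Pi(G')}\},$$
where $G'$ is a subgroup and $\rho\in\widehat G$. It is *proper* if $G'\ne0$.

**Theorem A.** *Let $h:X\to G$ be a morphism from a separated $F$-scheme of finite type, and let $K\in D^b_c(X,k)$. For all $i,m$, the set*
$$\{\chi\in\widehat G:\ \dim H^i_c(X,K\otimes h^*L_\chi)\ge m\}$$
*is a finite union of cosets. The same holds with $H^i$ in place of $H^i_c$.*

**Corollary B.** *Let $X$ be a smooth proper variety or a torus over $F$. Let $\Gamma\cong\mathbb Z_\ell^b$ be a quotient of $\pi_1^{\rm ab}(X)$. For every $K\in D^b_c(X,\overline{\mathbb Q}_\ell)$, the jump loci of $K$ in $\operatorname{Hom}_{\rm cont}(\Gamma,\overline{\mathbb Q}_\ell^\times)$ are finite unions of translates of formal Lie subgroups, that is, of character groups of torsion-free quotients of $\Gamma$.*

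Write $e(K)$ for the compactly supported Euler characteristic.

**Theorem C.** *Let $N$ be a simple perverse sheaf on $G$, with coefficients in $k$ or $\overline{\mathbb F}_\ell$, such that $e(N)=0$. Then*
$$N\cong (f^*Q[r])_\rho ,$$
*where $f:G\to G/G'$ is the quotient by a subgroup of dimension $r>0$, $\rho$ is a character, and $Q$ is a simple perverse sheaf with $e(Q)>0$.*

In the classical topology, define cosets in the same way, using all characters of the topological fundamental group. For compact complex tori, subgroups are complex subtori.

**Theorem D.** *Let $k_0$ be any algebraically closed field of characteristic $\ell>0$.*

1. *Let $K$ be an algebraically constructible $k_0$-complex on a complex semi-abelian variety, or an analytically constructible one on a compact complex torus. Its jump loci are finite unions of cosets.*
2. *Let $X$ be a connected compact Kähler manifold or smooth complex quasi-projective variety. Every set $\{\chi\in\operatorname{Hom}(\pi_1X,k_0^\times):\dim H^i(X,L_\chi)\ge m\}$ is a finite union of torsion translates of subtori.*

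### Previous results

*Complex varieties, complex coefficients.* The structure theorem is due to Green–Lazarsfeld [GrL] and Simpson [Si], with extensions by Wang [Wa] and Budur–Wang [BW]. For constructible complexes and for Theorem C, see [KW, We1, Sc1, LMW].

*Base field of characteristic $p$.* Esnault and Kerz proved Corollary B for arithmetic $K$, with torsion translates. Directly after that theorem they state the expectation that it holds for all $K$, without torsion [EK, §1.2]. Li [Li] recently extended their theorem to mixed weights, still for arithmetic $K$. Gabber–Loeser [GaL] treated $\overline{\mathbb Q}_\ell$-sheaves on tori, assuming resolution of singularities for the structure of jump loci. For $\overline{\mathbb Q}_\ell$-sheaves defined over a finite field, Theorem C and vanishing outside finitely many cosets are due to Weissauer [We2] for abelian varieties and to Zurbuchen [Zu] for semi-abelian varieties.

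For arbitrary perverse sheaves on abelian varieties, the best result I know is that of Roy Choudhury and Shuddhodan [RS]. They prove generic vanishing and the codimension bound $2|i|$, with $\ell$-adic and with mod $\ell$ coefficients. These results bound the size of the loci but do not determine their shape.

*Complex varieties, coefficients of characteristic $\ell$.* Delzant [Dz] described the locus $H^1\neq0$ for compact Kähler manifolds. Bhatt–Schnell–Scholze [BSS] proved generic vanishing, and [RS] sharpened their codimension bound. For a fixed $X$, reducing the complex theorem gives D(2) only outside a finite set of primes.

**What is new.** Theorem A removes the arithmeticity hypothesis and allows modular coefficients. Its cosets come from algebraic subgroups, and finitely many suffice on the whole character group. Theorem C holds over every algebraically closed base field and with modular coefficients. Theorem D holds in all degrees and for all primes.

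### Method

We adapt the argument of Yun [Yu, §5] for Dolbeault cohomology of Hodge modules, which builds on [KW, Sc2]. A high convolution power moves all exceptional cohomology into perverse sheaves of Euler characteristic zero. These come from smaller groups, so one can induct on dimension. In §7 we observe that this needs neither purity nor the decomposition theorem. It needs only weak generic vanishing and Theorem C.

Most of the work is in Theorem C. Modulo $\ell$, every sheaf can be specialized to a finite field. There we use Frobenius invariance, as in [EK], together with Chai's rigidity method [Ch]. This produces a formal subtorus. A vanishing theorem along "irrational" formal subtori (§3) shows that it is algebraic. We then lift to $F$ (§5) and to adic coefficients (§6).

## 2. Conventions and standard facts

Functors are derived and Tate twists are suppressed. We write $E\subset k$ for a local field, with ring of integers $O$, uniformizer $\varpi$ and finite residue field $\Lambda$. We enlarge $E$ and $\Lambda$ when needed. The adic formalism [Ek] applies in both characteristics of $E$.

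For $O$-coefficients we use the usual middle perversity. A perverse $O$-sheaf killed by a power of $\varpi$ has finite length, and its constituents are simple perverse $\Lambda$-sheaves. Every perverse $E$-sheaf has a torsion-free perverse lattice. The reduction of such a lattice is perverse and has the same Euler characteristic.

Let $T=T(G)$ be the $\ell$-adic Tate module. Let $f:G\to B=G/G'$ be a quotient, let $r=\dim G'$, and let $a$ be the dimension of the abelian part of $G'$. Then $T(G')$ has rank $r+a$. The sequence $0\to\Pi(G')\to\Pi(G)\to\Pi(B)\to0$ is split exact.

**(F1)** The functor $f^*[r]$ is t-exact, preserves simple objects, and commutes with intermediate extension. If $P$ is perverse with field coefficients, $f_!P$ lies in perverse degrees $[-a,r]$ [BBD, 4.1–4.2]. By dévissage this also holds for torsion $O$-sheaves. If $Q={}^pH^r(f_!P)\neq0$, adjunction gives a nonzero map $P\to f^*Q[r]$.

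**(F2)** If $\chi$ is nontrivial on $\Pi(G')$, then $f_!L_\chi=0$. Hence $R\Gamma_c(G,(f^*K)_\chi)=0$ for every $K$.

**(F3)** We have $e(K_\chi)=e(K)$. Modulo $\varpi$, the sheaf $L_\chi$ is a tame sheaf tensored with a sheaf pulled back from the abelian quotient. So this follows from Deligne's theorem that $e$ depends only on ranks and wild ramification [Il].

**(F4)** For $K\in D^b_c(G,O)$, the *Mellin transform*
$$M(K)=M_G(K)=R\varprojlim_m R\Gamma_c(G,[\ell^m]^*K)$$
is formed along the trace maps. It is a perfect complex over the power series ring $O[[T]]$, compatible with change of coefficients [GaL; EK, §4]. Its fibre at a character $\chi$ of $T$ is $R\Gamma_c(G,K_\chi)$. Its restriction to $O[[T(B)]]$ is $M_B(f_!K)$. The same holds over $\Lambda$, where also
$$M_G(f^*K)\cong M_B(K)[-2r].\tag{1}$$
Indeed, the trace of $[\ell]$ acts on $H^j_c(G',\Lambda)$ by $\ell^{2r-j}$, so only $j=2r$ survives in the limit.

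For a saturated submodule $W\subset T$, put $\kappa_W=\operatorname{Frac}\Lambda[[T/W]]$. We will use that a nonzero element of $O[[T/W]]$ is nonzero at some character of $T/W$.

**Lemma 2.1.** *Let $N=IC(U,\mathcal L)$ be simple, with $U\subset G$ smooth, locally closed and $G'$-stable. Suppose that the restriction of $\mathcal L$ to the geometric generic fibre of $U\to U/G'$ has a quotient $L_\rho$. Then $N\cong(f^*Q[r])_\rho$ for some extension of $\rho$ to $\Pi(G)$ and some simple $Q$.*

*Proof.* Extend $\rho$ and twist, so that $\rho=1$. The sheaf $R^{2r}f_!\mathcal L$ of fibrewise coinvariants is lisse and nonzero on a dense open set. Over that set, $\mathcal L\to f^*R^{2r}f_!\mathcal L$ is surjective, hence an isomorphism by irreducibility. Take intermediate extensions. ∎

## 3. Vanishing along irrational subtori

Call a saturated submodule $W\subset T$ *irrational* in either of two cases:

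- $W=0$;
- $F=\overline{\mathbb F}_p$, the module $W$ is stable under the Frobenius of a model of $G$ over a finite field, and $W$ contains $T(G')$ for no nonzero subgroup $G'$.

**Proposition 3.1.** *Let $W$ be irrational.*

*(a) If $P$ is a perverse $k$-sheaf, some character $\chi$ of $T/W$ satisfies $H^i_c(G,P_\chi)=0$ for all $i\ne0$.*

*(b) If $P$ is a perverse $\Lambda$-sheaf, then $M(P)\otimes\kappa_W$ is concentrated in degree $0$, where it has dimension $e(P)$.*

*In particular, $e(P)\ge0$ in both cases.*

For abelian varieties and $W=0$, see [RS]. The first lemma adapts their Betti number estimate from multiplication maps to general isogenies.

**Lemma 3.2.** *Let $A$ be an abelian variety, $H$ an ample class, and $P$ a perverse $\Lambda$-sheaf on $A$. There is a constant $C$ with the following property. If $\varphi:A'\to A$ is an étale isogeny, $H'$ is very ample on $A'$, and $\epsilon\varphi^*H-H'$ is ample for some $0<\epsilon\le1$, then*
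$$\sum_{i\ne0}\dim H^i(A',\varphi^*P)\le C\epsilon\deg\varphi .$$

*Proof.* Cut by general members of $|H'|$ to obtain smooth subvarieties $A'=Y_0\supset\dots\supset Y_g$, where $g=\dim A$. Put $P_j=\varphi^*P|_{Y_j}[-j]$. The singular support of $P_j$ has dimension $\dim Y_j$, so a dimension count shows that $Y_{j+1}$ is properly transversal to it. Hence $P_{j+1}$ is perverse, and its formation commutes with duality [Sa, 8.13].

Since $Y_j\setminus Y_{j+1}$ is affine, $H^i(Y_j,P_j)$ injects into $H^{i+1}(Y_{j+1},P_{j+1})$ for $i<0$. The dual statement holds for $i>0$. Thus $b_j=\sum_{i\ne0}\dim H^i(Y_j,P_j)$ satisfies
$$b_j\le 2|e(P_{j+1})|+4b_{j+1},\qquad b_g=0.$$
It remains to bound $|e(P_j)|$ for $j\ge1$.

Characteristic cycles commute with properly transversal pullback. On a smooth projective variety, their intersection with the zero section is the Euler characteristic [Sa, 7.6, 7.13]. Let $s\in CH_*(A)$ be the Segre class of the conical cycle $CC(P)$. The Segre class of $CC(P_j)$ pushes forward to $\pm H'^j\cap\varphi^*s$, and $c(T^*Y_j)=(1-H')^{-j}$. Therefore
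$$e(P_j)=\pm\int_{A'}\Big(\frac{H'}{1-H'}\Big)^j\cap\varphi^*s .$$
For an effective $i$-cycle $Z$ on $A$,
$$0\le H'^i\cdot\varphi^*Z\le\epsilon^i\deg\varphi\,(H^i\cdot Z).$$
Write $s$ as a difference of effective cycles. Only terms with $i\ge j\ge1$ occur, which gives the bound. ∎

**Lemma 3.3.** *Let $W\subset T=T(A)$ be irrational. Let $\varphi_m:A_m\to A$ be the isogeny of $\ell$-power degree with $\varphi_mT(A_m)=W+\ell^mT$. For every $\epsilon>0$, there are $m$ and a very ample $H'$ on $A_m$ such that $\epsilon\varphi_m^*H-H'$ is ample.*

*Proof.* If $W=0$, take $\varphi_m=[\ell^m]$ and $H'=3H$. Otherwise put $\mathcal E=\operatorname{End}(A)$, and consider the additive group
$$I=\{\psi\in\mathcal E[1/\ell]:\ \psi W\subset T\}\supset\mathcal E .$$
We claim that $I$ is dense in $\mathcal E_{\mathbb R}$.

If not, some nonzero linear form $\lambda$ on $\mathcal E_{\mathbb R}$ is integral on $I$. It is rational because $I\supset\mathcal E$. The trace form of the semisimple algebra $\mathcal E_{\mathbb Q}$ is nondegenerate, so $\lambda(x)=\operatorname{Tr}(xu)$ for some $0\ne u\in\mathcal E_{\mathbb Q}$.

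Suppose that $y\in\mathcal E\otimes\mathbb Q_\ell$ kills $W$. Choose $\psi\in\mathcal E[1/\ell]$ with $\psi-y\in\mathcal E\otimes\mathbb Z_\ell$. Then $\psi\in I$, so $\lambda(y)\in\mathbb Z_\ell$. Such $y$ form a $\mathbb Q_\ell$-vector space, so $\lambda(y)=0$.

By Tate's theorem [Ta], the Frobenius of a large enough finite field acts semisimply on $T\otimes\mathbb Q_\ell$, with commutant $\mathcal E\otimes\mathbb Q_\ell$. Hence some $\theta\in\mathcal E\otimes\mathbb Q_\ell$ has kernel $W\otimes\mathbb Q_\ell$. We obtain $\operatorname{Tr}(x\theta u)=0$ for all $x$, so $\theta u=0$. The image of a suitable integer multiple of $u$ is then a nonzero abelian subvariety with Tate module in $W$. This contradiction proves the claim.

By density, we can choose $\psi\in I$ that is invertible in $\mathcal E_{\mathbb Q}$ and so small that $\epsilon H-3\psi^*H$ is ample. Choose $m$ with $\ell^m\psi\in\mathcal E$. Then $\psi\varphi_m$ maps $T(A_m)$ into $T$, so it is an isogeny $A_m\to A$. Take $H'=3(\psi\varphi_m)^*H$. ∎

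The next lemma follows an argument of Gabber–Loeser [GaL], with alterations in place of resolution. Let $\pi:G\to A$ be the quotient by the maximal torus.

**Lemma 3.4.** *Let $K\in D^b_c(G,k)$. There are finitely many pairs $(\gamma_\nu,c_\nu)$, where $c_\nu\in k^\times$ and $\gamma_\nu\ne0$ lies in the Tate module of a one-dimensional subtorus, with the following property. If a character $\chi$ of $T$ satisfies $\chi(\gamma_\nu)\ne c_\nu$ for all $\nu$, then $\pi_!K_\chi\cong\pi_*K_\chi$.*

*Proof.* Compactify $\pi$ to a $(\mathbb P^1)^n$-bundle by $j:G\hookrightarrow\overline G$. It suffices to make $j_*K_\chi$ vanish on the boundary. By dévissage, assume that $K=u_*\mathcal L$, where $u:U\hookrightarrow G$ is a smooth connected locally closed subvariety and $\mathcal L$ is lisse.

Choose a connected finite étale Galois cover $U'\to U$ on which $\mathcal L$ has pro-$\ell$ monodromy. Normalize the closure of $U$ in $\overline G$ in this cover. By Gabber's theorem [IT, Theorem 2.1], the normalization has a smooth alteration $Y$ of degree prime to $\ell$ in which the preimage $U''$ of $U'$ has simple normal crossing complement. By Hochschild–Serre for $U'\to U$, the trace for $U''\to U'$, and proper base change, it suffices to make $(U''\hookrightarrow Y)_*\mathcal L_\chi$ vanish at every point $y$ above $\overline G\setminus G$.

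Such a point lies on a component $D$ of $Y\setminus U''$ that maps into the boundary. The orders along $D$ of the fibre coordinates define a nonzero cocharacter of the torus. A generator $\delta_D$ of pro-$\ell$ inertia maps through this cocharacter to an element $\gamma_D\neq0$ of $T$.

The stalk at $y$ is the cohomology of the local tame fundamental group, which is abelian. It therefore vanishes unless $\chi(\gamma_D)^{-1}$ is an eigenvalue of $\delta_D$ on $\mathcal L$. There are finitely many components and eigenvalues. ∎

*Proof of Proposition 3.1.* First we prove (a) for an abelian variety. Let $\overline P$ be the reduction of a torsion-free lattice in $P$. Put $\Gamma=T/W$ and $M=M(\overline P)\otimes\Lambda[[\Gamma]]$.

The ring $\Lambda[[\Gamma]]$ is free of rank $\deg\varphi_m$ over $\Lambda[[\ell^m\Gamma]]$. Over this subring, the closed fibre of $M$ is $R\Gamma(A_m,\varphi_m^*\overline P)$. By semicontinuity,
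$$\deg\varphi_m\cdot\dim H^i(M\otimes\kappa_W)\le\dim H^i(A_m,\varphi_m^*\overline P).$$
Lemmas 3.2 and 3.3 force $H^i(M\otimes\kappa_W)=0$ for $i\ne0$. Semicontinuity over $O[[\Gamma]]$ now gives (a).

For general $G$, no $\gamma_\nu$ from Lemma 3.4 lies in $W$. Hence some character $\chi_1$ of $T/W$ satisfies $\pi_!P_{\chi_1}\cong\pi_*P_{\chi_1}$. This complex is perverse because $\pi$ is affine. It therefore suffices to show that the saturation $\overline W$ of $\pi(W)$ is irrational.

This is clear if $W=0$. Over $\overline{\mathbb F}_p$, the extension class of $G$ is torsion, so some abelian subvariety $A_1\subset G$ maps isogenously onto $A$. The Frobenius eigenvalues on the torus and on $A_1$ have different absolute values. Thus $W\otimes\mathbb Q_\ell$ is the direct sum of its intersections with their rational Tate modules. A nonzero subgroup of $A$ with Tate module in $\overline W$ would then give one of $A_1$ with Tate module in $W$. This proves (a).

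For (b), extend coefficients to $\Lambda((t))$, apply (a), and use semicontinuity over $\Lambda[[T/W]]$. ∎

## 4. Rigidity in characteristic $\ell$

The following is a form of Chai's rigidity theorem. We include a proof, following his method [Ch].

**Lemma 4.1.** *Suppose that $\sigma\in GL(T)$ has no root of unity as an eigenvalue. Every $\sigma$-stable prime $\mathfrak p\subset\Lambda[[T]]$ is the kernel of $\Lambda[[T]]\to\Lambda[[T/W]]$ for a saturated submodule $W$.*

*Proof.* Put $S=\Lambda[[T]]/\mathfrak p$; we may assume that $S\neq\Lambda$. Take the normalized blow-up of the closed point, and complete it at a regular closed point lying on the exceptional divisor. This gives a local injection $S\hookrightarrow\Lambda'[[u]]$, where $u=(u_1,\dots,u_n)$ and $\Lambda'/\Lambda$ is finite.

The kernel of $\Lambda'[[T]]\to\Lambda'[[u]]$ is a prime above $\mathfrak p$, stable under a power of $\sigma$. It suffices to treat that prime, so assume $\Lambda'=\Lambda$. Let $x_\gamma(u)$ be the image of $\gamma\in T$.

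After taking a further power, $\sigma=\exp\beta$ with $\beta\in\ell^2\operatorname{End}(T)$ injective. For $q$ a power of $|\Lambda|$, we have $\sigma^q\equiv1+q\beta\pmod{q^2}$. Hence
$$x_{\sigma^q\gamma}(u)\equiv x_\gamma(u)\,x_{\beta\gamma}(u^q)\pmod{(u)^{q^2}}.$$
Define $\Phi:\Lambda[[T]]\to\Lambda[[u,v]]$ by $\gamma\mapsto x_\gamma(u)x_{\beta\gamma}(v)$. Every $h\in\Phi(\mathfrak p)$ then satisfies $h(u,u^q)\in(u)^{q^2}$ for all such $q$.

If $h\ne0$, choose a monomial $u^Iv^J$ occurring in $h$ with $|J|$ minimal. For large $q$, no other monomial of $h$ contributes to $u^{I+qJ}$, and $|I|+q|J|<q^2$. This is a contradiction. So $\Phi(\mathfrak p)=0$.

Setting $u=0$ gives $\mathfrak p\subset\beta^{-1}\mathfrak p$. The endomorphism $\beta$ of $\Lambda[[T]]$ is finite, so these primes have the same dimension and are equal. Thus $\gamma\mapsto x_{\beta\gamma}(v)$ defines a second injection of $S$. The completed tensor product $S\widehat\otimes_\Lambda S\to\Lambda[[u,v]]$ of the two injections is injective. Since $\Phi(\mathfrak p)=0$, the comultiplication $\gamma\mapsto\gamma\otimes\gamma$ descends to $S$.

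The continuous dual of $S$ is therefore a translation-invariant unital subalgebra of the locally constant functions $T\to\Lambda$. Such an algebra consists of all locally constant functions on $T/W$, for a closed subgroup $W$. So $S=\Lambda[[T/W]]$. Since $S$ is a domain, $W$ is saturated. ∎

## 5. Theorem C with finite coefficients

It is enough to prove Theorem C without the condition $e(Q)>0$. Indeed, $e(Q)\ge0$, and if $e(Q)=0$ we apply the result again to $Q$.

Let $N=IC(U,\mathcal L)$ be an absolutely simple perverse $\Lambda$-sheaf with $e(N)=0$.

### 5.1. The case $F=\overline{\mathbb F}_p$

**Step 1: some twist of $N$ has nonzero cohomology.** Descend $G$, $U$ and $\mathcal L$ to a finite field $\mathbb F_q$. By Burnside's theorem, some element of the finite monodromy group has nonzero trace. By Chebotarev's theorem, after enlarging $\mathbb F_q$, the trace function $t_N$ on $\Delta=G(\mathbb F_q)$ is nonzero.

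Let $\mathcal L_\Delta$ be the rank one $\Lambda[\Delta]$-sheaf given by the Lang isogeny. The trace formula with coefficients in this finite ring [De, Rapport, 4.10] gives
$$\operatorname{Tr}\big(\mathrm{Frob},R\Gamma_c(G,N\otimes\mathcal L_\Delta)\big)=\sum_{x\in\Delta}t_N(x)[x]^{\pm1}\ne0,$$
where the sign is a fixed convention. After enlarging $\Lambda$, the regular representation of $\Delta$ is filtered by characters. So some twist of $N$ has nonzero cohomology. By (F3), we may replace $N$ by this twist. Then $M(N)\ne0$.

**Step 2: a component of the support.** Since $N$ descends to a finite field, Frobenius preserves the support of $M(N)$. A minimal prime $\mathfrak p$ of this support is stable under a power of Frobenius. The Frobenius eigenvalues on $T$ have absolute value $q$ or $q^{1/2}$. By Lemma 4.1, $\mathfrak p$ corresponds to a saturated $W\subset T$, stable under that power.

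The regular local ring $\Lambda[[T]]_{\mathfrak p}$ has dimension $\operatorname{rk}W$. The complex $M(N)_{\mathfrak p}$ has nonzero cohomology of finite length. Let $b_0\le b_1$ be the extreme degrees of its minimal free model, equivalently of $M(N)\otimes\kappa_W$. Then
$$b_1-b_0\ge\operatorname{rk}W.\tag{2}$$
Indeed, $\operatorname{Ext}^i(\kappa_W,M(N)_{\mathfrak p})$ vanishes for $i<b_0+\operatorname{rk}W$, by depth. It is nonzero in the lowest cohomological degree of $M(N)_{\mathfrak p}$, which is at most $b_1$.

**Step 3: the component is algebraic.** Let $G'$ be the largest subgroup with $T(G')\subset W$, and let $f,B,r,a$ be as in §2. Then $W/T(G')\subset T(B)$ is irrational. By (F4) and Proposition 3.1(b),
$$\dim H^i(M(N)\otimes\kappa_W)=e({}^pH^i(f_!N))\qquad\text{for all }i.$$
Thus $[b_0,b_1]\subset[-a,r]$ by (F1). Since $\operatorname{rk}W\ge r+a$, inequality (2) forces $W=T(G')$ and $b_1=r$. Hence $e({}^pH^r(f_!N))>0$.

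As $e(N)=0$, we must have $r>0$. By (F1), $N$ embeds in the shifted pullback of a perverse sheaf on $B$. Being simple, it is itself such a pullback. ∎

### 5.2. Arbitrary $F$

**Step 1: the stabilizer is infinite.** Spread out $G$ and $N$ over an integral scheme $S$ of finite type over $\mathbb Z[1/\ell]$. Also spread out the connected Galois cover trivializing $\mathcal L$. After shrinking $S$, this cover has geometrically connected fibres, intermediate extension commutes with passage to fibres, and the Euler characteristic is constant [BBD, 6.1]. So all geometric fibres $N_s$ are absolutely simple, with $e(N_s)=0$.

Write $\tau_x$ for translation by $x$. The condition $\operatorname{Hom}(N_s,\tau_x^*N_s)\ne0$ defines a constructible subset of $G_S$, by Deligne's generic base change theorem [De, Finitude] and noetherian induction. By §5.1, its fibre over every closed point of $S$ has positive dimension. So its generic fibre has positive dimension too.

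Thus $\{x\in G(F):\tau_x^*N\cong N\}$ is an infinite constructible group. It is closed, and its reduced identity component is a nonzero subgroup $G'$.

**Step 2: descent.** Take $U$ to be the largest smooth open subset of the support on which $N$ is a shifted lisse sheaf. It is $G'$-stable. Let $\alpha:G'\times U\to U$ be the action.

By generic base change and Schur's lemma, $R^0\mathrm{pr}_{1*}\mathcal Hom(\mathrm{pr}_2^*\mathcal L,\alpha^*\mathcal L)$ restricts to a lisse sheaf $L$ of rank one on a dense open $G^\circ\subset G'$. Evaluation gives
$$L\boxtimes\mathcal L\cong\alpha^*\mathcal L\quad\text{on }G^\circ\times U.\tag{3}$$
Restriction to $G^\circ\times\{x\}$ shows that $L$ extends to a lisse sheaf on $G'$. By normality, (3) extends to $G'\times U$.

Restriction to $G'\times(G'+x)$ now gives $\mathrm{sum}^*L\cong L\boxtimes L$. If $n$ is the order of $L$, then $[n]^*L\cong L^{\otimes n}$ is trivial. So $L=L_\rho$ for a character $\rho$ of $\Pi(G')$. By (3), Lemma 2.1 applies. ∎

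## 6. Theorem C with coefficients in $k$

Let $N=IC(U,\mathcal L)$ be simple with $e(N)=0$. Choose an $O$-lattice $\mathcal L_O$, and let $N_O$ be its intermediate extension. This has no nonzero subobject or quotient supported outside $U$. In particular it is torsion-free, so $N_O/\varpi$ is perverse of Euler characteristic zero.

Every constituent of $N_O/\varpi$ has $e=0$, since $e\ge0$ on perverse sheaves. After an unramified extension of $E$, §5 writes the constituents as
$$(f_j^*Q_j[r_j])_{\rho_j},\qquad f_j:G\to G/G_j,\quad r_j>0,\quad e(Q_j)>0 .$$
The subgroups $G_j$ might differ. Choose $j$ with $r_j$ minimal, and write $G',f,r,B$ for the corresponding data. Twisting by a Teichmüller lift, assume that this $\rho_j$ is trivial. Call a constituent *good* if it has the form $f^*Q[r]$ with $e(Q)>0$.

**Step 1: isolating the good constituents.** Let $\mathfrak p$ be the kernel of $O[[T]]\to\Lambda[[T(B)]]$. For a good constituent $C$, the complex $M(C)_{\mathfrak p}$ is nonzero and concentrated in degree $r$, by (1) and Proposition 3.1(b).

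For every other constituent it is zero. Indeed, by (F2), the Mellin transform of the $j$-th constituent vanishes unless $\rho_j$ is trivial on $\Pi(G_j)$. In that case we absorb $\rho_j$ into $Q_j$. By (1), nonvanishing at $\mathfrak p$ then requires $T(G_j)\subset T(G')$. This gives $G_j\subset G'$, hence $G_j=G'$ by minimality.

**Step 2: large quotients.** Let $\mathcal C$ be the Serre category of torsion perverse $O$-sheaves whose constituents are all shifted pullbacks by $f$. Let $C_n$ be the largest quotient of $N_O/\varpi^n$ in $\mathcal C$, and let $K_n$ be the kernel. Then $C_n=C_m/\varpi^n$ for $m\ge n$.

The sheaf $K_n$ has no nonzero quotient in $\mathcal C$. By (F1), $f_!K_n$ lies in perverse degrees $<r$. By Proposition 3.1(b), the localization of $M_B(f_!K_n)$ at the prime $(\varpi)$ lies in degrees $<r$. By (F4) and Nakayama's lemma, so does $M(K_n)_{\mathfrak p}$.

Step 1 now shows that $K_n$ has no good constituent. Since $N_O/\varpi^n$ has at least $n$ good constituents,
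$$\operatorname{length}C_n\ge n.\tag{4}$$

**Step 3: passage to the limit.** On $U$, the sheaf $C_n$ is the shift of a lisse quotient $\mathcal L_O/\mathcal K_n$. Suppose that $\bigcap_n\mathcal K_n\ne0$. By irreducibility, this intersection contains $\varpi^c\mathcal L_O$ for some $c$. Then $\varpi^cC_n$ is a quotient of $N_O$ supported outside $U$, so it is zero. This gives $C_n=C_c$ for all $n\ge c$, contradicting (4).

So $\bigcap_n\mathcal K_n=0$. By compactness, $\mathcal K_m\subset\varpi^n\mathcal L_O$ for $m\gg n$. Hence
$$\mathcal K_n=\mathcal K_m+\varpi^n\mathcal L_O=\varpi^n\mathcal L_O .$$
In particular $\operatorname{supp}N=\operatorname{supp}C_1$, which is $G'$-stable.

Every constituent of $C_n$ occurs in $C_1$. So there is one smooth, dense, $G'$-stable open subset $U_1$ of the support on which all $C_n$ and all their constituents are shifted lisse sheaves. Thus $\mathcal L_O$ extends from $U\cap U_1$ to $U_1$, and its reduction is an iterated extension of pullbacks by $f$.

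On the geometric generic fibre of $U_1\to U_1/G'$, the monodromy is therefore unipotent modulo $\varpi$, hence pro-$\ell$. The maximal pro-$\ell$ quotient of $\pi_1(G')$ is the abelian group $T(G')$ [BS]. So the restriction of $\mathcal L$ has a rank one quotient $L_\rho$ over $k$. Lemma 2.1 completes the proof of Theorem C. ∎

## 7. Convolution powers and Theorem A

**Proposition 7.1.** *Let $P$ be a perverse $k$-sheaf on $G$. Outside a finite union of proper cosets, $H^i_c(G,P_\chi)=0$ for all $i\ne0$.*

*Proof.* Let $g=\dim G$ and $d=g+1$. Put
$$P_d=\mathrm{sum}_!(P^{\boxtimes d}),\qquad \mathcal H^q={}^pH^q(P_d).$$
The Künneth formula gives
$$R\Gamma_c(G,(P_d)_\chi)\cong R\Gamma_c(G,P_\chi)^{\otimes d}.\tag{5}$$
Apply Proposition 3.1(a), with $W=0$, to $P\oplus\bigoplus_q\mathcal H^q$. At the resulting character, (5) and the perverse spectral sequence show that $e(\mathcal H^q)=0$ for $q\ne0$.

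All constituents of these $\mathcal H^q$ have $e=0$. By Theorem C and (F2), there is a finite union $\Theta$ of proper cosets such that $R\Gamma_c(G,\mathcal H^q_\chi)=0$ for all $q\ne0$ and $\chi\notin\Theta$.

For $\chi\notin\Theta$, the complex (5) is therefore isomorphic to $R\Gamma_c(G,\mathcal H^0_\chi)$, which lies in degrees $[-g,g]$. If $H^i_c(G,P_\chi)\ne0$, then (5) has cohomology in degree $(g+1)i$. Hence $i=0$. ∎

*Proof of Theorem A.* By the projection formula and duality, it suffices to treat $H^i_c$ with $X=G$. We induct on $\dim G$; the case $G=0$ is trivial.

Apply Proposition 7.1 to all perverse cohomology sheaves of $K$. By (F3), outside a finite union $\Theta$ of proper cosets,
$$\dim H^i_c(G,K_\chi)=n_i:=e({}^pH^iK).$$
For any $\chi$, a general character $\psi$ of $T$ satisfies $\chi\psi\notin\Theta$. So the dimension is at least $n_i$ everywhere, by semicontinuity in (F4). The jump locus is therefore all of $\widehat G$ if $m\le n_i$, and is contained in $\Theta$ if $m>n_i$.

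Each coset in $\Theta$ has the form $\rho\cdot f^*\widehat B$, for a quotient $f:G\to B$ with $\dim B<\dim G$. On this coset,
$$H^i_c(G,K_{\rho\cdot f^*\psi})=H^i_c\big(B,(f_!K_\rho)_\psi\big).$$
By induction, the jump locus meets it in a finite union of cosets. ∎

*Proof of Corollary B.* Take for $h:X\to G$ the Albanese map, or the identity of the torus. Then $\Gamma$ is a quotient of $T(G)$. A coset defined by $G'$ meets the character group of $\Gamma$ in the empty set or in a translate of the character group of $\Gamma/\operatorname{im}T(G')$. The latter is a finite union of translates of a formal Lie subgroup. ∎

## 8. Proof of Theorem D

In the classical topology, jump loci are Zariski closed in the character torus, and $e(K_\chi)$ is constant. The induction in §7 applies unchanged. For part (1), it therefore suffices to prove Proposition 7.1 for a simple perverse $k_0$-sheaf $P=IC(U,\mathcal L)$.

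**Semi-abelian varieties.** Let $Z$ be the closed locus where $H^i_c(G,P_\chi)\ne0$ for some $i\ne0$. Since $\pi_1(U)$ is finitely generated, we may assume that $k_0$ has finite transcendence degree over $\mathbb F_\ell$.

Choose a point on each irreducible component of $Z$. Let $R\subset k_0$ be a finitely generated $\mathbb F_\ell$-algebra containing the values of these characters, the entries of the monodromy of $\mathcal L$, and a transcendence basis of $k_0$. By Noether normalization, $R$ is finite over a polynomial ring. Send its variables to algebraically independent elements of $\mathbb F_\ell[[t]]$. This extends to an embedding
$$k_0\hookrightarrow k=\overline{\mathbb F_\ell((t))}$$
that maps $R$ into the integers $O$ of a local field.

The monodromy now lies in the profinite group $GL_n(O)$. By the comparison theorems [BBD, 6.1.2], $P\otimes k$ comes from an étale perverse sheaf. The two have the same twisted cohomology at unit-valued characters. By Proposition 7.1, the unit-valued points of $Z(k)$ lie in finitely many proper cosets.

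On each component of $Z$, the unit-valued points form a nonempty open set for the valuation topology, so they are Zariski dense. Hence, on each component, restriction to $\pi_1(G')$ is constant for some nonzero subgroup $G'$. This property descends to $k_0$.

**Compact complex tori.** Let $X$ be the support of $P$. After translating and passing to a subtorus, assume that $X-X$ generates $G$. Let $G_0$ be the smallest subtorus such that $G/G_0$ is algebraic, and let $f:G\to G/G_0$ be the quotient. If $G_0=0$, the previous case applies by Chow's theorem. So assume $G_0\ne0$.

By Ueno's theorem [Ue, Theorem 10.9], the quotient of an irreducible subvariety $Y\subset G$ by its connected stabilizer is algebraic. So if $Y-Y$ generates $G$, then $Y$ is $G_0$-stable. In particular, $X$ is $G_0$-stable.

We claim that every prime divisor $D\subset X$ is also $G_0$-stable. If $f(D)\ne f(X)$, then $D=f^{-1}f(D)$ by dimension. Otherwise, the subtorus $G_1$ generated by $D-D$ surjects onto $G/G_0$, and it meets $G_0$ in codimension at most one in $G_0$. So $G/G_1$ has dimension at most one and is algebraic. Hence $G_0\subset G_1$, so $G_1=G$, and Ueno's theorem applies to $D$.

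Local systems on manifolds extend across analytic subsets of codimension at least two. We may therefore take $U$ to be $G_0$-stable. The image of $\pi_1(G_0)$ in $\pi_1(U)$ is central, so it acts on $\mathcal L$ by a character. Thus $P$ is a twist of a shifted pullback from $G/G_0$, and all its twisted cohomology vanishes outside one proper coset. This proves (1).

**Part (2).** Let $h:X\to G$ be the Albanese or quasi-Albanese map. It identifies $H_1(X,\mathbb Z)/\text{torsion}$ with $\pi_1(G)$. So the character variety of $X$ is a finite union of translates of that of $G$, by characters $\tau$. Applying (1) to each $h_*L_\tau$ shows that the jump loci are finite unions of translated subtori.

These loci are defined over $\mathbb F_\ell$. Each component therefore contains an $\overline{\mathbb F}_\ell$-point, and every such point is torsion. ∎
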